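\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,textwidth=5.9in,top=1.1in,bottom=1.1in,centering]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thrm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tp}{\tilde\phi}
\newcommand{\vk}{\varkappa}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title[The Sawada--Kotera and Kaup--Kupershmidt equations]{On the sharp well-posedness of the Sawada--Kotera and Kaup--Kupershmidt equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Sawada--Kotera and Kaup--Kupershmidt equations on the line. These integrable fifth-order equations are known to be locally well-posed in $H^s$ for $s\geq 2$. We prove that both are locally well-posed for every $s\geq-1$ and that both are ill-posed for every $s<-1$. The solutions are global when the data lie in the image of $L^2$ under the Miura map. The proof rests on the perturbation determinant of a third-order Lax operator, which supplies both a priori estimates and a family of commuting flows.
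\end{abstract}

\maketitle

\section{Introduction}

This article concerns solutions $u\colon\R_t\times\R_x\to\R$ of the Sawada--Kotera equation,
\begin{equation}\label{SK}\tag{SK}
u_t=u_{xxxxx}+5uu_{xxx}+5u_xu_{xx}+5u^2u_x,
\end{equation}
and of the Kaup--Kupershmidt equation,
\begin{equation}\label{KK}\tag{KK}
u_t=u_{xxxxx}+5uu_{xxx}+\tfrac{25}2u_xu_{xx}+5u^2u_x.
\end{equation}
The first was introduced in \cite{SK,CDG} and the second in \cite{Kaup}. Up to scaling, there is only one other nonlinear integrable equation of this shape, namely the fifth-order member of the Korteweg--de Vries (KdV) hierarchy; see \cite{SW}.

Bringmann, Killip, and Vi\c san \cite{BKV} proved that the fifth-order KdV equation is well-posed in $H^{-1}$, and Klaus, Koch, and Liu \cite{KKL} extended this to the whole KdV hierarchy. These arguments are built on the Schr\"odinger operator and do not apply to \eqref{SK} or \eqref{KK}.

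For these two equations, the best result in Sobolev spaces that we know of is local well-posedness for $s\geq2$. It is due to Kenig and Pilod \cite{KP} and to Guo, Kwak, and Kwon \cite{GKK}, following Ponce \cite{Ponce} and Kwon \cite{Kwon}, and it makes no use of integrability. Picard iteration fails in every $H^s$ \cite{Pilod}, although it succeeds in spaces that impose additional conditions at low frequency \cite{Grunrock,Kato}. Long-time asymptotics for localized data are studied by inverse scattering in \cite{WZ}.

We determine the exact range of Sobolev spaces in which these equations are well-posed. Let $B_R$ denote the set of real-valued $u$ with $\|u\|_{H^{-1}}<R$, and let $H^\infty=\bigcap_sH^s$.

\begin{thrm}[Local well-posedness]\label{t:LWP}
Consider either \eqref{SK} or \eqref{KK}. For each $R>0$ there is a time $T\simeq\la R\ra^{-10}$ such that every $u_0\in H^\infty\cap B_R$ gives rise to a solution $u\in C([-T,T];H^\infty)$. For each $-1\leq s<2$, the map $u_0\mapsto u$ extends uniquely to a continuous map
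\[
H^s\cap B_R\to C([-T,T];H^s).
\]
The resulting solutions satisfy
\begin{equation}\label{LS main}
\sup_{h\in\R}\int_{-T}^T\int_h^{h+1}u^2+u_x^2\,dx\,dt\lesssim_R1.
\end{equation}
\end{thrm}

Together with \cite{KP}, this gives local well-posedness for all $s\geq-1$. As in \cite{KV,BKV,HG}, well-posedness at low regularity means that the solution map for smooth data has a continuous extension. From the classical theory we need only one fact \cite{Ponce,Kwon,KP}: data in $H^\infty$ give rise to unique solutions in $C_tH^\infty$, with a lifespan bounded below in terms of the $H^4$ norm.

Below $H^{-1}$ there is no continuous extension, even if the solutions are only measured as distributions:

\begin{thrm}[Ill-posedness]\label{t:ill}
For either equation there are $T_0>0$ and solutions $u_n,u_*\in C([0,T_0];H^\infty)$ with the following properties. The initial data lie in $C_c^\infty$ and $u_n(0)\to u_*(0)$ in $H^s$ for every $s<-1$. However, there is no $T\in(0,T_0]$ for which $u_n\to u_*$ in $\mathcal D'((0,T)\times\R)$.
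\end{thrm}

In contrast with \cite{BKV}, Theorem~\ref{t:LWP} cannot be made global in time for \eqref{SK}. This can be read off from the classical two-soliton formula \cite{SK} with wave numbers $4\pm3i$. Indeed,
\[
\tau=\sqrt{\tfrac{33}{208}}\cosh(4x-3116t)+\cos(3x-237t)
\]
solves Hirota's equation $(D_x^6-D_xD_t)\tau\cdot\tau=0$, so $u=6(\log\tau)_{xx}$ solves \eqref{SK} while $\tau>0$. We have $\tau>0$ at $t=0$, but $\tau<0$ at $t=\pi/2100$, $x=779t$. Thus $u$ is a Schwartz solution that blows up. Rescaling makes its initial data arbitrarily small in $H^s$ for any $s\geq-1$.

There is nevertheless a natural class of large, rough data for which both equations have global solutions. To treat them together, we set
\[
(\nu,\gamma)=(0,1)\ \text{ for \eqref{SK}}\qquad\text{and}\qquad(\nu,\gamma)=(\tfrac12,\tfrac14)\ \text{ for \eqref{KK}}.
\]

\begin{thrm}[Global solutions]\label{t:global}
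If $u_0=-w_x-\gamma w^2$ for a real-valued $w\in L^2$, then the solution of Theorem~\ref{t:LWP} extends to all times, and
\[
\sup_{t\in\R}\|u(t)\|_{H^{-1}}\lesssim\|w\|_{L^2}+\|w\|_{L^2}^2.
\]
If in addition $u_0\in H^s$ for some $-1\leq s<2$, then $u\in C(\R;H^s)$.
\end{thrm}

This Miura map was found by Fordy and Gibbons \cite{FG}. We do not decide whether every $H^{-1}$ solution of \eqref{KK} is global.

We now describe the proofs. Writing primes for $x$-derivatives, both equations have the Hamiltonian form \cite{FO}
\begin{equation}\label{Ham}
u_t=X_\infty:=\cJ P_\infty=G_\infty',\qquad\cJ:=\p^3+4\gamma u\p+2\gamma u',
\end{equation}
where
\[
P_\infty:=u''+\tfrac1{2\gamma}u^2\qquad\text{and}\qquad G_\infty:=u''''+5uu''+5(1-\gamma)(u')^2+\tfrac53u^3.
\]
Their Lax operator is
\[
L:=\p^3+u\p+\nu u'.
\]

We take our lead from Harrop-Griffiths' work \cite{HG} on the good Boussinesq equation, whose Lax operator also has order three. There, the renormalized perturbation determinant is evaluated at real parameters $\pm\kappa$ and integrated against powers of $\kappa$. This yields Sobolev bounds and equicontinuity of orbits, extending the method of \cite{KVZ,KT}. We apply this idea to $L$ and combine it with the method of commuting flows of Killip and Vi\c san \cite{KV}. The same combination is used for the Boussinesq equation by Chen and Shan \cite{CS}. As in \cite{HKV,BKV}, we need a local smoothing estimate for the difference between the true and approximate flows.

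Two obstacles arise. First, the Hilbert--Schmidt bounds behind the determinant in \cite{HG} require $u\in H^{-1/2}$. To reach $H^{-1}$, we express the determinant through the substitution
\begin{equation}\label{Gardner}
u=\cG_\kappa(\theta):=-\theta''-\gamma(\theta')^2-3\kappa(e^\theta)'-\kappa^2(e^{2\theta}-e^{-\theta}).
\end{equation}
This is a Riccati form of the equation $L\psi=\kappa^3\psi$. Such second-order equations appear in the theory of B\"acklund transformations \cite{SatK,MC}. Here \eqref{Gardner} plays the role that the Gardner transform plays in \cite{KKL}.

Second, and more seriously, the determinant is not coercive. Its quadratic part is a multiple of
\begin{equation}\label{D}
\int_\R\frac{\xi^2|\hat u(\xi)|^2}{D_\kappa(\xi)}\,d\xi,\qquad\text{where}\qquad D_\kappa(\xi):=\xi^4+3\kappa^2\xi^2+9\kappa^4,
\end{equation}
which degenerates at $\xi=0$. Neither equation conserves the $L^2$ norm, and the blowup above shows that this is a real obstruction.

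We therefore control low frequencies dynamically. The function $e^\theta$ is a conserved density whose current contains two fewer derivatives than that of $u$. As a result, this current is bounded by one factor of the local smoothing norm, which is uniform in space, times one factor of the local $H^{-1}$ norm, which is square integrable in space. This closes the following estimates, and the same mechanism shows that the commuting flows converge.

\begin{thrm}[A priori estimates]\label{t:AP}
There are $\delta_1,T_0,C_0>0$ such that each $u_0\in H^\infty\cap B_{\delta_1}$ gives rise to a solution $u\in C([-T_0,T_0];H^\infty)$. It satisfies \eqref{LS main} on this interval, with an absolute constant, and
\[
\sup_{|t|\leq T_0}\|u(t)\|_{H^{-1}}\leq C_0\|u_0\|_{H^{-1}}.
\]
\end{thrm}

Section~\ref{s:det} constructs the determinant, its flows, and their currents. Section~\ref{s:AP} estimates these currents and proves Theorem~\ref{t:AP}, along with equicontinuity. Theorems~\ref{t:LWP}, \ref{t:ill}, and~\ref{t:global} are deduced in Section~\ref{s:WP}.

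\section{The perturbation determinant}\label{s:det}

We begin by fixing notation. The Fourier transform is unitary, and for $|\kappa|\geq1$ we write $\|f\|_{H^s_\kappa}^2=\int(\kappa^2+\xi^2)^s|\hat f|^2\,d\xi$.

We fix real-valued $\chi,\omega\in C_c^\infty$ such that $\chi=1$ on $[-4,4]$, $\omega=1$ on $[-1,1]$, and $\omega$ is supported in $(-2,2)$. Their translates by $h$ are denoted $\chi_h,\omega_h$, and we set $I_h=(h-2,h+2)$. Plancherel's theorem and Peetre's inequality give, uniformly in $\kappa$,
\begin{equation}\label{localize}
\sup_h\|\chi_hf\|_{H^s_\kappa}^2\lesssim\|f\|^2_{H^s_\kappa}\simeq\int_\R\|\chi_hf\|_{H^s_\kappa}^2\,dh,
\end{equation}
and likewise for $\omega$.

The part of a functional $\Theta(u)$ that is homogeneous of degree $\ell$ is denoted $\Theta^{[\ell]}$. We identify it with the corresponding symmetric $\ell$-linear map. A translation invariant $\ell$-linear operator $T$ has \emph{symbol} $p$ if it sends $(e^{i\xi_1x},\dots,e^{i\xi_\ell x})$ to $p(\xi)e^{i(\xi_1+\dots+\xi_\ell)x}$. If $\ell\geq2$ and $|p(\xi)|\leq\sum_iw(\xi_i)$, then Young's inequality gives
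\begin{equation}\label{Young}
\Bigl|\int f\,T(u,\dots,u)\,dx\Bigr|\lesssim_\ell\|\hat f\|_{L^1}\|w\hat u\|_{L^2}\|u\|_{L^2}\|\hat u\|_{L^1}^{\ell-2}.
\end{equation}

Let us relate \eqref{Gardner} to $L$. Given smooth $u$ and $\theta$, put $r=\kappa e^\theta$ and $v=r+\nu\theta'$, and let $\psi>0$ solve $\psi'=v\psi$. Since $\psi'''/\psi=v''+3vv'+v^3$, we find that
\begin{equation}\label{Riccati}
\frac{L\psi-\kappa^3\psi}\psi=\begin{cases}r\,\bigl(u-\cG_\kappa(\theta)\bigr)&\text{for \eqref{SK}},\\(\frac12\p+v)\bigl(u-\cG_\kappa(\theta)\bigr)&\text{for \eqref{KK}}.\end{cases}
\end{equation}
In the second case we have used that
\begin{equation}\label{KK Miura}
2v'+v^2+\cG_\kappa(\theta)=\kappa^2e^{-\theta}\qquad\text{for \eqref{KK}}.
\end{equation}

We will need the products of the eigenfunctions with parameters $\kappa$ and $-\kappa$. If $\cG_\kappa(a)=u=\cG_{-\kappa}(b)$ with $\kappa\geq1$, we set $y=(a'-b')/\kappa$. For \eqref{SK} we define
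\[
F=\frac3{1+e^{a+b}(e^a+e^b+y)},\qquad Z=\tfrac12(e^a+e^b)F,\qquad E=e^{a+b}F,
\]
and for \eqref{KK} we define
\[
F=\frac6{(e^a+e^b+\frac12y)^2+e^{-a}+e^{-b}},\qquad Z=F,\qquad E=\tfrac12(e^a+e^b+\tfrac12y)F.
\]

\begin{lem}\label{l:Gardner}
There are $c_0,\delta_0>0$ such that for all real $|\kappa|\geq1$ and $u\in B_{\delta_0}$, the equation $\cG_\kappa(\theta)=u$ has exactly one solution $\theta_\kappa(u)$ with $\|\theta\|_{H^1_\kappa}\leq c_0|\kappa|^{1/2}$. It satisfies $\|\theta_\kappa\|_{H^1_\kappa}\simeq\|u\|_{H^{-1}_\kappa}$.

Further, let $\kappa\geq1$ and let $\Theta$ be any of $\theta_{\pm\kappa}$, $e^{\theta_\kappa}-1$, $Z-1$, $E-1$.
\begin{enumerate}[(i)]
\item We have $\Theta=\sum_{\ell\geq1}\Theta^{[\ell]}$, where
\begin{equation}\label{series}
\|\Theta^{[\ell]}(f_1,\dots,f_\ell)\|_{H^1_\kappa}\leq C^\ell\kappa^{-\frac{\ell-1}2}\prod_i\|f_i\|_{H^{-1}_\kappa}.
\end{equation}
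\item The symbol of $\Theta^{[\ell]}$ is $\kappa^{-2\ell}\sigma_\ell(\xi/\kappa)$, where $\sigma_\ell$ is smooth and bounded, with bounded derivatives. For $Z$ and $E$ we have $\sigma_\ell(-\xi)=\sigma_\ell(\xi)$.
\item Setting $\mathfrak t(h)=\sum_{n\in\mathbb Z}e^{-|n|/4}\|\chi_{h+n}u\|_{H^{-1}}$, we have
\begin{equation}\label{locality}
\|\Theta(u)-\Theta(\chi_hu)\|_{H^1(I_h)}\lesssim\kappa^{-10}\,\mathfrak t(h).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The rescaling $u\mapsto\kappa^{-2}u(\cdot/|\kappa|)$, $\theta\mapsto\theta(\cdot/|\kappa|)$ reduces us to $|\kappa|=1$. The rescaled potential has $H^{-1}$ norm $|\kappa|^{-1/2}\|u\|_{H^{-1}_\kappa}$. The equation then reads
\[
\theta=-R_\pm\bigl[u+\gamma(\theta')^2\pm3(e^\theta-1)\theta'+e^{2\theta}-e^{-\theta}-3\theta\bigr],\qquad R_\pm=(\p^2\pm3\p+3)^{-1}.
\]
The symbol of $R_\pm$ has modulus $D_1^{-1/2}\simeq\la\xi\ra^{-2}$. As $H^1$ is an algebra and $L^1\subset H^{-1}$, the contraction principle gives a solution in $H^1$ that is analytic on a small complex ball in $H^{-1}$.

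Subtracting the equations for $a$ and $b$ gives
\begin{equation}\label{y}
\bigl(\p+1+\gamma(a'+b')\bigr)y=a'-b'-3(e^a+e^b)'-e^{2a}+e^{-a}+e^{2b}-e^{-b}.
\end{equation}
The operator on the left is a small perturbation of $\p+1$, both from $H^1$ to $L^2$ and from $L^2$ to $H^{-1}$. Hence $y$ is analytic with values in $H^1$, and so are $Z-1$ and $E-1$. Cauchy's estimates and polarization yield \eqref{series}. We choose $\delta_0$ much smaller than the radius of this ball, so that $\Theta(\chi_hu)$ is also defined.

For (ii), induction on $\ell$ shows that the symbol of $\theta^{[\ell]}$ is the symbol of $R_\pm$ at $\xi_1+\dots+\xi_\ell$, multiplied by a function that is bounded together with its derivatives. The claimed property therefore holds for $a,b,a',b'$, and it is preserved by products. The reflection $x\mapsto-x$ exchanges $a$ and $b$, so it commutes with $y$, $Z$, and $E$. This gives evenness.

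For (iii), observe that $d\Theta(u)$ is built from $R_\pm$, $(\p+1)^{-1}$, $\p$, and multiplication operators by composition and Neumann series. Conjugation by $e^{\pm x/2}$ replaces $\p$ by $\p\mp\frac12$, which preserves the mapping properties of all of these. Undoing the scaling, we get
\begin{equation}\label{weighted}
\|e^{\pm\kappa x/2}d\Theta(u)f\|_{H^1_\kappa}\lesssim\|e^{\pm\kappa x/2}f\|_{H^{-1}_\kappa}
\end{equation}
for compactly supported $f$. Now split $u-\chi_hu$ using a partition of unity at unit scale. Each piece lies at distance $d\geq2$ from $I_h$, so \eqref{weighted} gains a factor $e^{-\kappa d/2}\lesssim\kappa^{-10}e^{-d/4}$. Integrating along the segment from $\chi_hu$ to $u$ proves \eqref{locality}.
\end{proof}

By the Leibniz rule and interpolation, \eqref{series} implies
\begin{equation}\label{tame}
\|\p^n\Theta^{[\ell]}(u)\|_{H^1_\kappa}\leq\ell^nC^\ell\bigl(\kappa^{-\frac12}\|u\|_{H^{-1}_\kappa}\bigr)^{\ell-1}\|\p^nu\|_{H^{-1}_\kappa}.
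\end{equation}
In particular, $\Theta$ maps $H^n\cap B_{\delta_0}$ smoothly into $H^{n+2}$, with a bound that is linear in $\|u\|_{H^n}$.

For $\kappa\geq1$, $\theta=\theta_\kappa(u)$, and $r=\kappa e^\theta$, we define
\begin{equation}\label{rho}
\rho_\kappa:=\gamma(\theta')^2+\frac{(r-\kappa)^3}r=-u-3\kappa(r-\kappa)-(\theta'+3r)',\qquad\alpha(\kappa;u):=\int_\R\rho_\kappa\,dx.
\end{equation}
The first expression for $\rho_\kappa$ shows that $\alpha$ is analytic on $B_{\delta_0}$, with
\begin{equation}\label{alpha}
\alpha^{[2]}=\gamma\int\frac{\xi^2|\hat u|^2}{D_\kappa}\,d\xi\qquad\text{and}\qquad|\alpha^{[\ell]}(f_1,\dots,f_\ell)|\leq C^\ell\kappa^{1-\frac\ell2}\prod_i\|f_i\|_{H^{-1}_\kappa}.
\end{equation}
Formally, $\alpha=-3\kappa\log\det_2\bigl[(\p^3-\kappa^3)^{-1}(L-\kappa^3)\bigr]$, but we will only use the definition \eqref{rho}.

\begin{lem}\label{l:identities}
Let $u\in H^\infty\cap B_{\delta_0}$ and $\kappa\geq1$, and set $Y=Z''+uZ$. Then
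\begin{gather}
\cJ E=6\gamma\kappa^2Z',\label{id1}\\
-\tfrac9{2\gamma}\kappa^4E'=Y'''+\tfrac1\gamma uY'+3\nu(u''Z'+3u'Z''),\label{id2}\\
\frac{\delta\alpha}{\delta u}=E-1.\label{id3}
\end{gather}
\end{lem}

\begin{proof}
Let $\phi,\tp>0$ be the functions associated to $a,b$ as in \eqref{Riccati}, so that $L\phi=\kappa^3\phi$ and $L\tp=-\kappa^3\tp$. The bilinear expression
\[
W(f,g):=f''g-f'g'+fg''+ufg
\]
satisfies $W(f,g)'=gLf-fL^*g$. We have $L^*\p=-\p L$ for \eqref{SK} and $L^*=-L$ for \eqref{KK}. So if we take $\phi^*=\tp'$, respectively $\phi^*=\tp$, then $L^*\phi^*=\kappa^3\phi^*$ and $W(\phi,\phi^*)$ is constant. Set
\[
\Omega=\phi'\tp-\phi\tp',\qquad K=\phi'\tp',\qquad S=\phi''\tp'-\phi'\tp''.
\]
Inserting the logarithmic derivatives of $\phi,\tp$ and using \eqref{KK Miura}, we find that
\[
W(\phi,\phi^*)=\begin{cases}S-\kappa^3\phi\tp=-3\kappa^3\phi\tp/F&\text{for \eqref{SK}},\\(\p^2+u)(\phi\tp)-3K=3\kappa^2\phi\tp/F&\text{for \eqref{KK}}.\end{cases}
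\]
We may therefore normalize so that $\phi\tp=F$. The eigenvalue equations now give
\begin{align}
F'''&=3K'-uF'-2\nu u'F,\label{e1}\\
\Omega''&=S-u\Omega+2\kappa^3F,\qquad S'=\kappa^3F'+\nu u'\Omega,\label{e2}\\
K''&=2\phi''\tp''-2uK-\nu u'F'-\kappa^3\Omega,\label{e3}\\
(\phi''\tp'')'&=-uK'-\nu u'(F''-2K)-\kappa^3\Omega'.\label{e4}
\end{align}

For \eqref{SK} we have $S=\kappa^3(F-3)$, and so, using \eqref{e2},
\begin{equation}\label{SK dict}
\Omega=2\kappa Z,\qquad K=-\kappa^2E,\qquad F=1+\tfrac2{3\kappa^2}Y.
\end{equation}
Then \eqref{id1} follows from \eqref{e3} and \eqref{e4}, while \eqref{id2} follows from \eqref{e1}. For \eqref{KK} we have instead
\begin{equation}\label{KK dict}
F=Z,\qquad\Omega=2\kappa E,\qquad K=\tfrac13Y-\kappa^2.
\end{equation}
Then \eqref{id1} follows from \eqref{e2}, while \eqref{id2} follows from \eqref{e3} and \eqref{e4}.

For \eqref{id3}, let a dot denote the derivative in a direction $f\in C_c^\infty$. By \eqref{weighted} and \eqref{tame}, $\dot\theta\in L^1\cap H^\infty$. The function $\dot\phi=\phi\,(\int_{-\infty}^x\dot r+\nu\dot\theta)$ solves $(L-\kappa^3)\dot\phi=-f\phi'-\nu f'\phi$. Integrating $W(\dot\phi,\phi^*)'$ over $\R$ gives
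\[
W(\phi,\phi^*)\int\dot r\,dx=-\int\phi^*(f\phi'+\nu f'\phi)\,dx.
\]
In both cases this says that $-3\kappa\int\dot r\,dx=\int Ef\,dx$. Now \eqref{id3} follows from the second expression for $\rho_\kappa$.
\end{proof}

For $\kappa\geq2$, the Hamiltonian $-\frac9{2\gamma}\kappa^4\alpha(\kappa)$ has gradient $P_\kappa$ and generates the vector field $X_\kappa$, where
\[
P_\kappa:=-\tfrac9{2\gamma}\kappa^4(E-1),\qquad X_\kappa:=\cJ P_\kappa=G_\kappa',\qquad G_\kappa:=9\kappa^4u-27\kappa^6(Z-1).
\]
To compare these with \eqref{Ham}, we introduce the Fourier multiplier
\begin{equation}\label{m}
m(\xi):=\frac{\la\xi\ra}{\sqrt{\kappa^2+|\xi|^2}}\simeq\min\Bigl\{1,\frac{\la\xi\ra}\kappa\Bigr\}.
\end{equation}

\begin{lem}\label{l:symbols}
If $u\in H^\infty\cap B_{\delta_0}$, then $Z-1\to0$, $P_\kappa\to P_\infty$, and $G_\kappa\to G_\infty$ in $H^\infty$ as $\kappa\to\infty$. The symbols $p_\ell$ of $(P_\infty-P_\kappa)^{[\ell]}$ and $g_\ell$ of $(G_\infty-G_\kappa)^{[\ell]}$ satisfy
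\begin{gather}
|p_1|\lesssim m^2\la\xi\ra^2,\qquad|p_2|\lesssim m^2,\qquad|p_\ell|\lesssim_\ell\kappa^{4-2\ell}\quad(\ell\geq3),\label{p}\\
|g_\ell|\lesssim m^2\la\xi\ra^{6-2\ell}\quad(\ell\leq3),\qquad|\nabla g_2|\lesssim m^2\la\xi\ra,\qquad|g_\ell|\lesssim_\ell\kappa^{6-2\ell}\quad(\ell\geq4),\label{g}\\
-g_2(\xi,-\xi)+\la\xi\ra^{-2}\gtrsim m(\xi)^2\la\xi\ra^2,\label{positive}
\end{gather}
uniformly for $\kappa\geq2$. The symbols of $G_\infty$ satisfy \eqref{g} and \eqref{positive} with $m=1$.
\end{lem}

\begin{proof}
For fixed $u\in H^\infty\cap B_{\delta_0}$, the estimate \eqref{tame} shows that the terms of high degree in $Z$ and $E$ are $O(\kappa^{-n})$ in $H^\infty$, for any given $n$. We Taylor expand the symbols of the remaining terms. This shows that $Z-1$ and $E-1$ have asymptotic expansions in positive powers of $\kappa^{-2}$, with coefficients in $H^\infty$.

In particular $Y\to u$, so \eqref{id2} gives $P_\kappa'\to P_\infty'$. As $\p$ is injective on $H^\infty$, comparing coefficients gives $P_\kappa\to P_\infty$. Then $G_\kappa'=\cJ P_\kappa\to G_\infty'$, and so $G_\kappa\to G_\infty$ in the same way.

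The symbol of $P_\kappa^{[\ell]}$ has the form $\kappa^{4-2\ell}\sigma(\xi/\kappa)$, with $\sigma$ even and as in Lemma~\ref{l:Gardner}(ii). For $\ell\leq2$, the convergence just proved identifies the symbol of $P_\infty^{[\ell]}$ as the Taylor polynomial of $\sigma$ of degree $4-2\ell$. By evenness, the remainder vanishes to order $6-2\ell$ at the origin. This proves \eqref{p}, and \eqref{g} is obtained in the same manner.

Finally, the quadratic part of the identity $(G_\infty-G_\kappa)'=\cJ(P_\infty-P_\kappa)$ reads
\[
g_2=-(\xi_1+\xi_2)^2p_2+\gamma\,\frac{(2\xi_1+\xi_2)p_1(\xi_1)+(\xi_1+2\xi_2)p_1(\xi_2)}{\xi_1+\xi_2}.
\]
Thus $g_2(\xi,-\xi)=\gamma(3+\xi\p_\xi)p_1(\xi)$. By \eqref{alpha} and \eqref{id3},
\[
-p_1(\xi)=\xi^2\Bigl(1-\frac{9\kappa^4}{D_\kappa(\xi)}\Bigr)\simeq\frac{\xi^4}{\kappa^2+\xi^2}.
\]
As $-p_1$ increases with $|\xi|$, we obtain \eqref{positive}. For $G_\infty$ itself, the corresponding value is $-5\gamma\xi^2$.
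\end{proof}

From now on we write $\theta=\theta_1(u)$, $r=e^\theta$, and $\rho=\rho_1$, while $Z$ and $E$ still depend on $\kappa$. A \emph{monomial of order $n$} is an expression $e^{k\theta}\prod_i\p^{n_i}\theta$ with $k\in\mathbb Z$, $n_i\geq1$, and $\sum n_i=n$.

\begin{prop}\label{p:flows}
There is a differential operator $\cK=\sum_{n=0}^4k_n\p^n$, independent of $\kappa$, with the following properties. Each $k_n$ is a linear combination of monomials of order at most $4-n$. If $u\in H^\infty\cap B_{\delta_0}$ and $2\leq\kappa\leq\infty$, then $dr(u)X_\kappa=j_\kappa'$, where
\begin{equation}\label{j}
j_\kappa=\frac{2\gamma rP_\kappa+\cK Z-9\kappa^{-2}r}{1-\kappa^{-6}}\qquad\text{and}\qquad j_\infty=2\gamma rP_\infty+\cK1.
\end{equation}
Moreover, for all $\vk\geq1$ we have
\begin{equation}\label{commute}
d\alpha(\vk;u)X_\kappa=0\qquad\text{and}\qquad dX_\infty(u)X_\kappa=dX_\kappa(u)X_\infty.
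\end{equation}
\end{prop}

\begin{proof}
Take $\kappa<\infty$, and let $v$ and $\psi$ be associated to $\theta$, so that $L\psi=\psi$. We use the classical squared eigenfunction construction. If $Lf=\mu f$ and $L^*g=\mu g$ with $\mu\neq1$, then $I_g:=W(\psi,g)/(1-\mu)$ satisfies
\begin{equation}\label{squared}
I_g'=g\psi\qquad\text{and}\qquad(L-1)(fI_g)=3(fg)'\psi'+3(f'g)'\psi.
\end{equation}
This lets us solve the linearized eigenvalue equation
\begin{equation}\label{linearized}
(L-1)\dot\psi=-\dot u\psi'-\nu\dot u'\psi.
\end{equation}

\smallskip\noindent\emph{Case 1: The equation \eqref{SK}.} By \eqref{squared} and \eqref{SK dict}, the function $\dot\psi=\phi I_{\tp'}-\tp I_{\phi'}$ solves \eqref{linearized} with $\dot u=6\kappa Z'$. We have
\[
I_{\tp'}=\frac{\psi''\tp'-\psi'\tp''-\kappa^3\psi\tp}{1-\kappa^3}\qquad\text{and}\qquad I_{\phi'}=\frac{\psi''\phi'-\psi'\phi''+\kappa^3\psi\phi}{1+\kappa^3},
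\]
so that
\[
(1-\kappa^6)\frac{\dot\psi}\psi=-2\kappa^5rE+(\kappa^3F'-\Omega)(r'+r^2)-(\kappa^3F''-\Omega')r-2\kappa^3F.
\]
Set $\dot r=(\dot\psi/\psi)'$ and $\dot\theta=\dot r/r\in H^\infty$. Linearizing \eqref{Riccati} shows that $d\cG_1(\theta)\dot\theta=\dot u$, and hence $\dot r=dr(u)\dot u$. Inserting \eqref{SK dict}, we arrive at
\begin{equation}\label{r flow}
(1-\kappa^{-6})\,dr(u)\bigl[-27\kappa^6Z'\bigr]=\bigl(-9\kappa^4rE+\cK Z\bigr)',
\end{equation}
where
\[
\cK Z=(3Y'-9Z)(r'+r^2)-(3Y''-9Z')r-6Y.
\]

\smallskip\noindent\emph{Case 2: The equation \eqref{KK}.} Now $\dot\psi=\phi I_{\tp}+\tp I_\phi$ solves \eqref{linearized} with $\dot u=-6Z'$. The function $M=\psi^2/(2r)$ satisfies $M'=\psi^2=2rM$, and $(I_\phi I_{\tp})'=\psi\dot\psi$. So if we set $\dot r=(I_\phi I_{\tp}/M)'$ and $\dot\theta=\dot r/r$, then
\[
\dot\theta=2\dot\psi/\psi-2I_\phi I_{\tp}/M,\qquad\text{and hence}\qquad(\dot\psi/\psi)'=\dot r+\tfrac12\dot\theta'.
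\]
Writing $q=v'+v^2+u$, we have $W(\psi,\phi)/\psi=\phi''-v\phi'+q\phi$. Therefore
\[
(1-\kappa^6)\frac{I_\phi I_{\tp}}{\psi^2}=\phi''\tp''-vK'+(v^2-2q)K+qZ''-qvZ'+q^2Z.
\]
We eliminate $\phi''\tp''$ using \eqref{e3}. The coefficient of $K$ becomes $u+v^2-2q$, which equals $-1/r$ by \eqref{KK Miura}. By \eqref{KK dict}, the right-hand side is then $\kappa^4E+\kappa^2/r-\cK Z/(9r)$, where
\[
\cK Z=3Y-9r\bigl[\tfrac16Y''-\tfrac13vY'+qZ''+(\tfrac14u'-qv)Z'+q^2Z\bigr].
\]
In particular $\dot\theta\in H^\infty$. Linearizing \eqref{Riccati} shows that $\dot u-d\cG_1(\theta)\dot\theta$ is a constant multiple of $\psi^{-2}$. It is bounded and $\psi^{-2}$ is not, so it vanishes. Thus \eqref{r flow} holds in this case too.

\smallskip
The functions $u$ and $q$ are combinations of monomials of order at most two, and $v$ is one of order at most one. So $\cK$ has the stated form in both cases. Since $dr(u)u'=r'$, the identity \eqref{r flow} gives the formula for $j_\kappa$. The formula for $j_\infty$ follows by sending $\kappa\to\infty$ and using Lemma~\ref{l:symbols}.

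The same computation applies with eigenvalue $\vk^3\neq\kappa^3$ in place of $1$. Together with \eqref{rho}, it shows that $d\rho_\vk(u)X_\kappa$ is the derivative of a function in $H^\infty$. This proves the first identity in \eqref{commute}, the cases $\vk=\kappa$ and $\kappa=\infty$ following by continuity.

The second identity is the usual consequence of the first. Write $P=P_\infty$ and $Q=P_\kappa$. These are gradients, so $dP$ and $dQ$ are symmetric. We have just shown that $\int P\cJ Q\,dx$ vanishes identically. Differentiating this in $u$ gives
\[
dP\,\cJ Q-dQ\,\cJ P=-2\gamma(PQ'-P'Q).
\]
Hence $dX_\infty X_\kappa-dX_\kappa X_\infty$ equals $2\gamma$ times
\[
-\cJ(PQ'-P'Q)+(2P'+P\p)\cJ Q-(2Q'+Q\p)\cJ P,
\]
which vanishes by the Leibniz rule.
\end{proof}

In what follows, we subtract from $j_\kappa$ and $j_\infty$ their constant values at $u=0$, so that both belong to $H^\infty$.

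\section{A priori estimates}\label{s:AP}

We treat two evolutions in parallel. For the \emph{full flow} we set
\[
(X,G,j)=(X_\infty,G_\infty,j_\infty),\qquad m=1,\qquad\eta(u)=\|u\|_{H^{-1}}.
\]
For the \emph{difference flow} we take $m$ as in \eqref{m} and set
\[
(X,G,j)=(X_\infty-X_\kappa,\,G_\infty-G_\kappa,\,j_\infty-j_\kappa),\qquad\eta(u)=\|u\|_{H^{-1}}^{2/3}\|u\|_{H^{-1}_\kappa}^{1/3}.
\]
In both cases, local smoothing is measured by
\[
\Lambda(h):=\|m(\chi_hu)\|_{H^1}.
\]
All constants are independent of $\kappa\geq2$. Since $m(\xi)\lesssim\la\xi-\xi'\ra m(\xi')$, multiplication by a test function is bounded in the norm $\|mf\|_{H^1}$.

We first record some local bounds for $\theta$.

\begin{lem}\label{l:theta}
Let $u\in H^\infty\cap B_{\delta_0}$, $I=I_h$, and $U=1+\|u\|_{H^1(I)}$. Then $\|\theta\|_{H^3(I)}\lesssim U$. If $f$ is supported in $I$ and $\|f\|_{H^3}\lesssim1$, then $\|rf\|_{H^3}\lesssim U$, and
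\[
\Bigl|\int f\,\cK z\,dx\Bigr|\lesssim U\|z\|_{H^1(I)},\qquad\Bigl|\int fj_\infty\,dx\Bigr|\lesssim U\|\theta\|_{H^1(I)}.
\]
\end{lem}

\begin{proof}
All norms are taken on $I$. Recall that $\|\theta\|_{H^1}\lesssim1$. From \eqref{Gardner}, its derivative, and the Gagliardo--Nirenberg inequality,
\[
\|\theta\|_{H^3}\lesssim U+(1+\|\theta'\|_{L^\infty})\|\theta\|_{H^2}\lesssim U+\|\theta\|_{H^3}^{3/4}.
\]
This gives the first bound. The Gagliardo--Nirenberg inequality also yields two facts. Monomials of order at most three are $O(U)$ in $L^2$. Monomials of order at most four with at least two differentiated factors are $O(U\|\theta\|_{H^1})$ in $L^1$.

In $\int f\,\cK z\,dx$, we integrate by parts until $z$ carries at most one derivative and $\theta''''$ does not appear. We then use the first fact for terms containing $z'$, and both facts for terms containing $z$.

The current $j_\infty$ is a combination of monomials of order at most four, and its part of order zero is $O(|\theta|)$. In a monomial with just one differentiated factor, we integrate by parts until that factor is $\theta'$ or a second such factor appears. The last bound then follows from the second fact.
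\end{proof}

The next proposition is our main estimate.

\begin{prop}\label{p:currents}
Let $u\in H^\infty\cap B_{\delta_0}$. For both flows we have
\begin{align}
-\int\omega_h^2\,G\,dx&\geq c\|m(\omega_hu)\|_{H^1}^2-C\|u\|_{H^{-1}}\Lambda(h)^2-C\bigl(1+\Lambda(h)^{3/2}\bigr),\label{G est}\\
\|\omega_hj\|_{H^{-3}}&\leq\bigl(1+\Lambda(h)\bigr)\mathfrak e(h),\qquad\text{where}\quad\|\mathfrak e\|_{L^2}+\|\mathfrak e\|_{L^\infty}\lesssim\eta(u).\label{j est}
\end{align}
\end{prop}

\begin{proof}
Fix $h$ and write $u_h=\chi_hu$, $A=\|u_h\|_{H^{-1}}$, and $\eps=\|mu_h\|_{H^{-1}}\leq A$. If $A=0$, then only the errors from \eqref{locality} and the terms involving $\|\theta\|_{H^1(I_h)}$ remain in what follows, so we assume $A>0$.

Let $m_N=\min\{1,N/\kappa\}$ for the difference flow and $m_N=1$ for the full flow. Define $N\geq1$ by
\[
m_NN^2A=A+\Lambda=:\Lambda_*.
\]
The function $u_h$ obeys the same bounds as if it had frequency $N$. Indeed, using $A$ where $\la\xi\ra\leq N$ and $\Lambda$ where $\la\xi\ra>N$, we get
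\begin{equation}\label{N}
\begin{gathered}
\|u_h\|_{L^2}\lesssim NA,\qquad\|u_h\|_{H^1}\lesssim N^2A,\qquad\|\hat u_h\|_{L^1}\lesssim N^{3/2}A,\\
\eps\lesssim m_NA,\qquad\|m^2u_h\|_{H^{-1}}\lesssim m_N^2A,\qquad\|m^2u_h\|_{L^2}\lesssim m_N^2NA.
\end{gathered}
\end{equation}
By interpolation we also have $\|mu_h\|_{L^2}\leq(\eps\Lambda)^{1/2}$.

\smallskip\noindent\emph{Proof of \eqref{G est}.} By \eqref{locality}, replacing $G(u)$ by $G(u_h)$ costs $O(1)$. The linear term contributes $O(1)$ because $\omega$ is smooth.

For the quadratic term, Plancherel's theorem shows that
\[
\int\omega_h^2\,G^{[2]}(u_h)\,dx-\int g_2(\xi,-\xi)|\widehat{\omega_hu}(\xi)|^2\,d\xi
\]
is a constant multiple of
\[
\iiint\bigl[g_2(\xi_1,\xi_2)-g_2(\xi,-\xi)\bigr]\hat\omega_h(\xi-\xi_1)\hat\omega_h(-\xi-\xi_2)\hat u_h(\xi_1)\hat u_h(\xi_2)\,d\xi\,d\xi_1\,d\xi_2.
\]
By \eqref{g}, the bracket is $O\bigl(\la\xi-\xi_1\ra^C\la\xi+\xi_2\ra^Cm(\xi_1)\la\xi_1\ra m(\xi_2)\bigr)$. The integral is therefore $O(\Lambda\|mu_h\|_{L^2})=O(\Lambda^{3/2})$. Now \eqref{positive} produces the first term on the right of \eqref{G est}.

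By \eqref{Young}, \eqref{g}, and \eqref{N}, the cubic term is $O(m_N^2N^{7/2}A^3)=O(A\Lambda_*^2)$.

Terms of degree $\ell\geq4$ occur only for the difference flow. By \eqref{series},
\[
\|G^{[\ell]}(u_h)\|_{L^\infty}\lesssim\kappa^6(C\kappa^{-1/2}A)^\ell.
\]
If $N\geq\kappa$, these sum to $O(\kappa^4A^4)=O(A^2\Lambda_*^2)$. If $N<\kappa$, the terms with $\ell\geq12$ sum to $O(1)$. For $4\leq\ell\leq11$ we use \eqref{Young} instead, obtaining
\[
\kappa^{6-2\ell}N^{2+\frac32(\ell-2)}A^\ell\lesssim\kappa^{-2}N^5A^4\leq A^2\Lambda_*^2.
\]
This proves \eqref{G est}.

\smallskip\noindent\emph{Proof of \eqref{j est}.} By duality, it suffices to bound $\int fj\,dx$ for $f$ as in Lemma~\ref{l:theta}. For the full flow, that lemma gives the result with $\mathfrak e(h)\simeq\|\theta\|_{H^1(I_h)}$. For the difference flow we will prove it with
\[
\mathfrak e(h)\simeq A^{2/3}\eps^{1/3}+\kappa^{-2}\bigl(\mathfrak t(h)+\|\theta\|_{H^1(I_h)}\bigr).
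\]
Here $\eps=\|u_h\|_{H^{-1}_\kappa}\geq A/\kappa$. The required bounds on $\mathfrak e$ follow from H\"older's inequality and \eqref{localize}.

Writing $P=P_\infty-P_\kappa$, we have by \eqref{j} that
\[
(1-\kappa^{-6})j=2\gamma rP-\cK(Z-1)+9\kappa^{-2}(r-1)-\kappa^{-6}j_\infty.
\]
In Lemma~\ref{l:theta} we have both $U\lesssim1+\kappa\Lambda$ and $U\lesssim1+N^2A$. The first bound disposes of the last two terms. With \eqref{locality}, it also allows us to replace $u$ by $u_h$ in $P$ and $Z$.

By \eqref{series}, the symbol of $Z^{[1]}$ is $O((\kappa^2+\xi^2)^{-1})$. Using also \eqref{p} and \eqref{N},
\[
\|Z(u_h)-1\|_{H^1}+\|P^{[1]}u_h\|_{H^{-3}}\lesssim\|m^2u_h\|_{H^{-1}}+\eps^2\lesssim\min\{\eps,m_N^2A\}\leq m_N(A\eps)^{1/2}.
\]
As $m_NU\lesssim1+\Lambda$, Lemma~\ref{l:theta} shows that $\cK(Z-1)$ and $rP^{[1]}$ contribute $O((1+\Lambda)\mathfrak e)$.

For the remaining terms we only use that $\|rf\|_{H^1}\lesssim1$. By \eqref{Young}, the contribution of $rP^{[2]}$ is bounded by
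\[
\|m^2u_h\|_{L^2}\|u_h\|_{L^2}\lesssim(m_N^2NA)^{1/3}(\eps\Lambda_*)^{1/3}NA=\Lambda_*A^{2/3}\eps^{1/3}.
\]
For $\ell\geq3$, the estimate \eqref{series} gives $\|P^{[\ell]}(u_h)\|_{L^2}\lesssim\kappa^{7/2}(C\kappa^{-1/2}\eps)^\ell$. If $N\geq\kappa$, these sum to $O(\kappa^2\eps^3)=O(\Lambda_*\eps)$. If $N<\kappa$, the terms with $\ell\geq7$ sum to $O(\eps)$. For $3\leq\ell\leq6$, the estimate \eqref{Young} gives
\[
\kappa^{4-2\ell}N^{2+\frac32(\ell-2)}A^\ell\lesssim\kappa^{-2}N^{7/2}A^3\lesssim\Lambda_*\kappa^{-1/2}A\leq\Lambda_*(A\eps)^{1/2}.
\]
Each of these is $O((1+\Lambda)\mathfrak e)$, which proves \eqref{j est}.
\end{proof}

We now integrate these bounds in time.

\begin{prop}\label{p:AP}
There exist $0<\delta\leq\delta_0$, $0<T_0\leq1$, and $C_0\geq1$ with the following property. Let $J\subseteq[-T_0,T_0]$ be a compact interval containing zero. Suppose that $u\in C^1(J;H^\infty)$ takes values in $B_\delta$ and solves $u_t=X(u)$, for either flow. Then
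\begin{gather}
\sup_h\int_J\Lambda(t,h)^2\,dt\lesssim1,\label{LS}\\
\|r(t)-r(t')\|_{H^{-4}}\lesssim|t-t'|^{1/2}\sup_J\eta(u)\qquad\text{for all }t,t'\in J,\label{displacement}\\
\sup_J\|u\|_{H^{-1}}\leq C_0\|u(0)\|_{H^{-1}}.\label{bound}
\end{gather}
\end{prop}

\begin{proof}
By \eqref{rho} and Proposition~\ref{p:flows}, we have $\rho_t=-(G+3j+\theta_t'+3r_t)'$. Setting $\Psi_h(x)=\int_{-\infty}^x\omega_h^2$, we get
\[
\frac d{dt}\int\Psi_h\rho-\omega_h^2(\theta'+3r)\,dx=\int\omega_h^2(G+3j)\,dx.
\]
The integral on the left is $O(1)$ because $\|\theta\|_{H^1}\lesssim\delta$. Let $\mathcal L$ denote the left side of \eqref{LS}, which is finite since $u$ is smooth. We cover the support of $\chi$ by finitely many translates of $(-1,1)$ and apply Proposition~\ref{p:currents}. This gives
\[
\mathcal L\lesssim\sup_h\int_J\|m(\omega_hu)\|_{H^1}^2\,dt\lesssim1+\mathcal L^{3/4}+\delta\mathcal L,
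\]
and \eqref{LS} follows for small $\delta$.

Next, $r_t=j'$. By \eqref{localize}, \eqref{j est}, and the Cauchy--Schwarz inequality in time,
\[
\|r(t)-r(t')\|_{H^{-4}}^2\lesssim\int_\R\Bigl|\int_{t'}^t(1+\Lambda)\mathfrak e\,d\tau\Bigr|^2dh\lesssim(1+\mathcal L)\Bigl|\int_{t'}^t\int_\R\mathfrak e^2\,dh\,d\tau\Bigr|.
\]
This proves \eqref{displacement}.

Finally, let $\mathcal M=\sup_J\|u\|_{H^{-1}}$. The quantity $\alpha(1)=\gamma\|\theta'\|_{L^2}^2+O(\mathcal M^3)$ is conserved by \eqref{commute}. Moreover,
\[
\|u\|_{H^{-1}}\simeq\|r-1\|_{H^1}\simeq\|\theta'\|_{L^2}+\|r-1\|_{H^{-4}}.
\]
Thus \eqref{displacement} gives $\mathcal M\lesssim\|u(0)\|_{H^{-1}}+(\delta^{1/2}+T_0^{1/2})\mathcal M$. This yields \eqref{bound} once $\delta$ and $T_0$ are small.
\end{proof}

With the $H^{-1}$ norm under control, the determinant takes care of high frequencies. The weighted sums and the induction on $s$ below are adapted from \cite[Section~3]{HG}. Recall that a bounded subset of $H^s$ is \emph{equicontinuous} if the Fourier tails of its elements tend to zero uniformly in $H^s$. Equivalently, $u(\cdot+h)\to u$ uniformly on the set as $h\to0$. For $\cQ\subseteq H^\infty\cap B_\delta$ we define
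\[
\cQ^*:=\{u\in H^\infty\cap B_\delta:\alpha(\,\cdot\,;u)=\alpha(\,\cdot\,;u_0)\text{ on }[1,\infty)\text{ for some }u_0\in\cQ\}.
\]

\begin{lem}\label{l:equi}
Let $-1\leq s<2$. If $\cQ$ is bounded and equicontinuous in $H^s$, then so is $\cQ^*$. If $\cQ$ is bounded in $H^4$, then so is $\cQ^*$.
\end{lem}

\begin{proof}
If $u\in\cQ^*$ corresponds to $u_0\in\cQ$, then \eqref{alpha} gives
\[
\int_{|\xi|\geq\kappa}\xi^{-2}|\hat u|^2\,d\xi\lesssim\|u_0\|_{H^{-1}_\kappa}^2+\kappa^{-1/2}.
\]
This settles the case $s=-1$.

For $-1<s<2$ we use $\beta(\kappa)=16\alpha(2\kappa)-\alpha(\kappa)$. Its quadratic part has symbol
\[
\frac{\gamma\xi^4(15\xi^2+36\kappa^2)}{D_\kappa D_{2\kappa}}\simeq\frac{\xi^4}{(\kappa^2+\xi^2)^3}.
\]
Summing over dyadic $\kappa\geq\kappa_0$, we obtain
\begin{equation}\label{sum}
\sum_{\kappa\geq\kappa_0}\kappa^{2s+2}\beta^{[2]}(\kappa)\simeq_s\|u''\|_{H^{s-2}_{\kappa_0}}^2.
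\end{equation}
We claim that for $-1\leq\sigma<2$,
\begin{equation}\label{beta}
|\beta(\kappa)-\beta^{[2]}(\kappa)|\leq C(\|u\|_{H^\sigma})\bigl(\kappa^{-2\sigma-5/2}+\kappa^{-6}\bigr).
\end{equation}
For $\sigma\leq0$ this follows from \eqref{alpha} and the bound $\|u\|_{H^{-1}_\kappa}\leq\kappa^{-1-\sigma}\|u\|_{H^\sigma}$.

For $\sigma>0$, the terms of degree $\ell\geq5$ sum to $O(\kappa^{-13/2})$ by \eqref{alpha}. When $\ell=3,4$, we split each factor at the frequencies $\kappa/3$ and $\kappa$. If one factor has frequency above $\kappa$, then another has frequency above $\kappa/3$, and \eqref{alpha} gives $O(\kappa^{-2\sigma-7/2})$.

It remains to consider the part $u_{\mathrm{lo}}$ of $u$ with $|\xi|\leq\kappa$. By \eqref{id3} and Lemma~\ref{l:Gardner}(ii), the symbol of $\alpha^{[\ell]}$ is $\kappa^{2-2\ell}$ times an even function of $\xi/\kappa$. For $\ell=3$, its value at the origin cancels in $\beta$. As the two largest frequencies are comparable,
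\[
|\beta^{[3]}(u_{\mathrm{lo}})|+|\beta^{[4]}(u_{\mathrm{lo}})|\lesssim\kappa^{-6}\bigl(\|u_{\mathrm{lo}}\|_{H^1}^2\|\hat u_{\mathrm{lo}}\|_{L^1}+\|u_{\mathrm{lo}}\|_{L^2}^2\|\hat u_{\mathrm{lo}}\|_{L^1}^2\bigr).
\]
This is $O(\kappa^{-6})$ if $\sigma\geq1$ and $O(\kappa^{-2\sigma-7/2}+\kappa^{-5})$ if $0<\sigma<1$, which proves \eqref{beta}.

Suppose that $\cQ^*$ is bounded in $H^\sigma$ and that $\sigma\leq s<\min\{2,\sigma+\frac14\}$. By \eqref{sum} and \eqref{beta}, there is $c>0$ such that
\[
\|u''\|_{H^{s-2}_{\kappa_0}}^2\lesssim\|u_0''\|_{H^{s-2}_{\kappa_0}}^2+\kappa_0^{-c}.
\]
Taking $\kappa_0=1$ transfers boundedness in $H^s$ from $\cQ$ to $\cQ^*$. Letting $\kappa_0\to\infty$ transfers equicontinuity. Starting from $\sigma=-1$, we reach any $s<2$ in finitely many steps.

For the last assertion, we expand $\alpha$ in powers of $\kappa^{-2}$, as in the proof of Lemma~\ref{l:symbols}. The coefficient of $\kappa^{-10}$ is $\frac\gamma{243}\|\p^4u\|_{L^2}^2$ plus integrals of products of $\ell$ copies of $u$, $3\leq\ell\leq6$, carrying $12-2\ell$ derivatives in total. By the Gagliardo--Nirenberg inequality and the bound in $H^{-1}$, these integrals are $O(1+\|u\|_{H^4}^{19/10})$. As this coefficient is the same for $u$ and $u_0$, the $H^4$ bound follows.
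\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:AP}]
Take $\delta_1=\delta/(4C_0^2)$. By \eqref{bound} and continuity, the smooth solution stays in $B_{C_0\delta_1}$ as long as it exists and $|t|\leq T_0$. By \eqref{commute} it stays in $\{u_0\}^*$, which is bounded in $H^4$ by Lemma~\ref{l:equi}. The solution therefore exists on all of $[-T_0,T_0]$. The claimed estimates are \eqref{LS} and \eqref{bound} for the full flow.
\end{proof}

\section{Well-posedness}\label{s:WP}

Let $\Phi(t)$ denote the solution map of Theorem~\ref{t:AP}, and let $\Phi_\kappa(t)$ denote the flow of $X_\kappa$. In a frame moving with speed $9\kappa^4$, the latter is the flow of
\[
u_t=-27\kappa^6Z(u)'.
\]
By Lemma~\ref{l:Gardner}, this is an ordinary differential equation with a Lipschitz vector field on $B_\delta$. Hence there is $\tau_\kappa>0$ such that solutions starting in $B_{\delta/2}$ remain in $B_\delta$ for $|t|\leq\tau_\kappa$. By \eqref{tame}, this flow preserves $H^\infty$ and is differentiable in each $H^n$ while it stays in $B_\delta$.

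\begin{prop}\label{p:converge}
If $u_0\in H^\infty\cap B_{\delta_1}$ and $\kappa\geq2$, then $\Phi_\kappa(t)u_0$ exists and lies in $B_\delta$ for $|t|\leq T_0$. If $\cQ\subseteq H^\infty\cap B_{\delta_1}$ is equicontinuous in $H^{-1}$, then
\[
\lim_{\kappa\to\infty}\sup_{u_0\in\cQ}\sup_{|t|\leq T_0}\|\Phi(t)u_0-\Phi_\kappa(t)u_0\|_{H^{-1}}=0.
\]
\end{prop}

\begin{proof}
Consider $u(\sigma,t)=\Phi_\kappa(t)\Phi(\sigma)u_0$ on the convex hexagon
\[
\mathcal H=\{(\sigma,t):|\sigma|,\,|t|,\,|\sigma+t|\leq T_0\}.
\]
By \eqref{commute}, both $\p_\sigma u$ and $X_\infty(u)$ solve the linearization of the $X_\kappa$ flow in the variable $t$. They agree at $t=0$, so $\p_\sigma u=X_\infty(u)$ wherever $u$ is defined. Thus $u$ solves the difference flow along each line on which $\sigma+t$ is constant.

Suppose that $u$ is defined, with values in $B_{\delta/2}$, on $\mathcal H\cap\{|t|\leq\tau\}$. This holds for $\tau=0$ by Theorem~\ref{t:AP}. Then $u$ is defined, with values in $B_\delta$, on $\mathcal H\cap\{|t|\leq\tau+\tau_\kappa\}$. Applying \eqref{bound} along the segment from $(\sigma+t,0)$ to $(\sigma,t)$ improves this to
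\[
\|u(\sigma,t)\|_{H^{-1}}\leq C_0\|\Phi(\sigma+t)u_0\|_{H^{-1}}\leq C_0^2\delta_1<\delta/2.
\]
After finitely many steps, $u$ is defined on all of $\mathcal H$. Taking $\sigma=0$ proves the first assertion.

If $u_0\in\cQ$, then $u$ takes values in $\cQ^*$ by \eqref{commute}. We apply \eqref{displacement} along the segment from $(t,0)$ to $(0,t)$ to get
\[
\|r(\Phi(t)u_0)-r(\Phi_\kappa(t)u_0)\|_{H^{-4}}\lesssim\sup_{u\in\cQ^*}\|u\|_{H^{-1}_\kappa}^{1/3}.
\]
By Lemma~\ref{l:equi}, the right side tends to zero as $\kappa\to\infty$.

The map $u\mapsto r-1$ is Lipschitz from $B_\delta$ to $H^1$ and commutes with translations. It therefore sends $\cQ^*$ to a bounded and equicontinuous subset of $H^1$. On such a set, uniform convergence in $H^{-4}$ implies uniform convergence in $H^1$. Since $u=\cG_1(\log r)$ is a Lipschitz function of $r-1\in H^1$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:LWP}]
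Both equations are invariant under $u\mapsto\lambda^{-2}u(\lambda^{-5}t,\lambda^{-1}x)$. For $\lambda\geq1$, this multiplies the $H^{-1}$ norm of the data by at most $\lambda^{-1/2}$. Choosing $\lambda\simeq\la R\ra^2$, it suffices to treat $R=\delta_1$ and $T=T_0$. Smooth solutions are then provided by Theorem~\ref{t:AP}.

Let $u_n\in H^\infty\cap B_{\delta_1}$ converge in $H^s$. The set $\cQ=\{u_n\}$ is bounded and equicontinuous in both $H^s$ and $H^{-1}$. For fixed $\kappa$, Gronwall's inequality gives
\[
\sup_{|t|\leq T_0}\|\Phi_\kappa(t)u_n-\Phi_\kappa(t)u_k\|_{H^{-1}}\lesssim_\kappa\|u_n-u_k\|_{H^{-1}}.
\]
Together with Proposition~\ref{p:converge}, this shows that $\Phi(t)u_n$ is Cauchy in $C([-T_0,T_0];H^{-1})$. These solutions take values in $\cQ^*$, which is equicontinuous in $H^s$ by Lemma~\ref{l:equi}. So they are also Cauchy in $C([-T_0,T_0];H^s)$.

This holds for every convergent sequence from the dense set $H^\infty\cap B_{\delta_1}$. Hence $\Phi$ has a unique continuous extension. The estimate \eqref{LS main} passes to the limit by weak lower semicontinuity.
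\end{proof}

The proof of ill-posedness follows an idea that Molinet \cite{Molinet} used for KdV: the Riccati variable has better weak continuity properties than $u$ does.

\begin{proof}[Proof of Theorem~\ref{t:ill}]
Fix a small, nonzero, real-valued $g\in C_c^\infty$. Set
\[
\theta_n(0)=n^{-1}g(x)\sin(nx),\qquad u_n(0)=\cG_1(\theta_n(0)),\qquad u_*(0)=-\tfrac\gamma2g^2.
\]
These data lie in $B_{\delta_1}$ and have a common compact support. Moreover, $u_n(0)\rightharpoonup u_*(0)$ weakly in $H^{-1}$. By Rellich's theorem, they converge in $H^s$ for every $s<-1$.

Let $u_n,u_*$ be the solutions from Theorem~\ref{t:AP}, and let $\theta_n(t)$ be the solution of $\cG_1(\theta)=u_n(t)$ from Lemma~\ref{l:Gardner}. The functions $\theta_n$ are bounded in $L^\infty_tH^1$. By \eqref{LS} and Lemma~\ref{l:theta}, they are also bounded in $L^2_tH^3_{\mathrm{loc}}$. By \eqref{displacement}, the functions $e^{\theta_n}-1$ are equicontinuous in time with values in $H^{-4}$.

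Along a subsequence, $\theta_n$ therefore converges to some $\theta_*$, both locally uniformly on $[0,T_0]\times\R$ and in $L^2_tH^2_{\mathrm{loc}}$. In particular $\theta_*(0)=0$, and $u_n\to\cG_1(\theta_*)$ as distributions.

Suppose that $u_n\to u_*$ in $\mathcal D'((0,T)\times\R)$. Then $u_*(t)=\cG_1(\theta_*(t))$ for almost every $t\in(0,T)$. For these $t$, the uniqueness in Lemma~\ref{l:Gardner} identifies $\theta_*(t)$ with $\theta(u_*(t))$. Both are continuous in $(t,x)$, so they agree at $t=0$. This gives $u_*(0)=\cG_1(0)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:global}]
First let $w\in H^\infty$. Let $u$ be the maximal smooth solution and put $P=P_\infty(u)$. We extend $w$ in time by solving the linear transport equation
\[
w_t=2\gamma(Pw)'-P''
\]
in $H^\infty$. The function $\tilde u=-w'-\gamma w^2$ then satisfies
\[
\tilde u_t=(\p+2\gamma w)\p(\p-2\gamma w)P=P'''+4\gamma P'\tilde u+2\gamma P\tilde u'.
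\]
By \eqref{Ham}, $u$ solves the same linear transport equation with the same data, so $\tilde u=u$. Consequently,
\[
\frac d{dt}\int\tfrac12w^2\,dx=-\int(w''+2\gamma ww')P\,dx=\int u'P\,dx=0.
\]
As $L^1\subset H^{-1}$, this gives the stated bound on $\|u(t)\|_{H^{-1}}$. The lifespan in Theorem~\ref{t:LWP} depends only on this norm, so $u$ is global.

For $w\in L^2$, we approximate by $w_n\in H^\infty$. The corresponding data converge in $H^{-1}$, and the solutions stay in a fixed ball $B_R$ for all time. Applying Theorem~\ref{t:LWP} on consecutive intervals of a fixed length shows that they converge, locally uniformly in time, to a global solution with the same bound. Regularity in $H^s$ persists on each of these intervals, again by Theorem~\ref{t:LWP}.
\end{proof}

\end{document}
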